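\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm,natbib,enumitem,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bbeta}{\bm{\beta}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mmse}{mmse}

\begin{document}

\title{Bayesian high-dimensional linear regression beyond posterior contraction:\\ Bernstein--von Mises theorems and efficiency}
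\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When the sample size, the dimension and the number of active covariates are of the same order, a spike-and-slab posterior neither contracts nor selects the true model. It is nevertheless used in this regime to report error bars for the noise variance, the sparsity level and the signal strength. We show that these error bars are asymptotically exact and efficient when the design is Gaussian and the coefficients follow the assumed family of priors. For every coefficient distribution with four moments, every noise level and every limit of $n/p$ other than a first-order transition point, we prove a posterior central limit theorem for additive functionals and local asymptotic normality of the marginal likelihood. The Fisher information is explicit: it is that of a Gaussian sequence model plus a term of rank one. We deduce a Bernstein--von Mises theorem for hierarchical spike-and-slab priors, and a closed-form efficiency bound for estimating the noise variance.
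\end{abstract}

\section{Introduction}\label{sec:intro}

Let a response vector $\Y\in\R^n$ be generated by the linear model
\begin{equation}\label{model}
\Y=\X\bbeta+\sigma\bm{\varepsilon},
\end{equation}
where $\X\in\R^{n\times p}$ has independent $\cN(0,1/p)$ entries, $\bbeta\in\R^p$ is unknown, $\sigma>0$ is the noise level and $\bm\varepsilon\sim\cN(0,\mathbf I_n)$. We study the proportional regime $n/p\to\delta\in(0,\infty)$, which allows $p>n$. A fixed fraction of the covariates is active, and each of them explains a vanishing share of the variance of $\Y$. The goal is inference on $\sigma^2$, on the number of active covariates, and on other aggregate features of $\bbeta$.

The standard Bayesian tool for this purpose is a hierarchical spike-and-slab prior,
\begin{equation}\label{prior}
\begin{split}
(\sigma^2,\rho)&\sim g,\\
j\in\xi&\text{ with probability }\rho,\text{ independently for }j=1,\dots,p,\\
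\beta_j/\sigma&\sim P_0\text{ for }j\notin\xi,\qquad \beta_j/\sigma\sim P_1\text{ for }j\in\xi,
\end{split}
\end{equation}
with a spike $P_0$ and a slab $P_1$. In genetics, priors of this type are used to attach credible intervals to heritability and to the number of causal variants \citep{guan2011,zhou2013}.

The theory of these priors is well developed when the number $s$ of active covariates satisfies $s\log p=o(n)$. In that regime \citet{jiang2019} prove, for generic spikes and slabs, that the posterior locates $\sigma^2$ within $\sqrt{s\log p/n}$, contracts around the true coefficients, and selects the true model under a beta-min condition. Their results extend those of \citet{narisetty2014} and \citet{castillo2015}. Normal approximations in that regime \citep{castillo2015,li2026} also rest on contraction. None of this applies when $s$, $n$ and $p$ are comparable, because the posterior then remains spread over exponentially many models.

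For the proportional regime, the available theory is of first order. The limiting mutual information and Bayes risk are known \citep{reeves2019,barbier2019}, and so are low-dimensional posterior marginals \citep{celentano2023,saenz2026}. The prior can be estimated consistently in various settings \citep{mukherjee2023,fan2023,fan2025}. Limit distributions have been obtained where a product measure approximates the posterior well: by \citet{lee2025} for linear functionals at low signal-to-noise ratio, and by \citet{lee2026} for variational empirical Bayes with $p=o(n)$. Marginals alone cannot give error bars for sums of $p$ terms, since the weak posterior correlations add up to a contribution of leading order.

There is also a frequentist literature on estimating $\sigma^2$ when $n\asymp p$ \citep{bayati2013,dicker2014,dicker2016,jiang2016,janson2017}. It provides consistent estimators and, in several cases, their limit distributions. To our knowledge, the Fisher information of the marginal likelihood has not been determined for non-Gaussian coefficients, and so it has not been known how accurate an estimator can be.

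This paper develops the second-order theory. First, we show that additive functionals of $(\bbeta,\bm\varepsilon)$ are asymptotically normal under the posterior, with an explicit variance. Second, we show that the marginal likelihood is locally asymptotically normal (LAN) in the coefficient distribution and the noise variance jointly, and we compute its Fisher information. Third, we obtain a Bernstein--von Mises theorem for the prior \eqref{prior}, so that its credible intervals have exact asymptotic coverage. Finally, we derive an efficiency bound for $\sigma^2$ when the coefficient distribution is unknown. We assume no log-concavity, bounded support or high noise. The results also hold in the phase where no efficient algorithm is known to approximate the posterior mean.

Several ideas in the proofs come from earlier work. We use the cavity method, which gives central limit theorems for spin glasses at high temperature \citep{talagrand2011,guerra2002}, together with the approximate normality of random projections \citep{diaconis1984}. Averaging over a small perturbation of the experiment to control correlations is a standard device; see \citet{montanari2008}. The passage from complete to observed data follows \citet{louis1982} and \citet{lecam1988}. The additional steps here are a closed linear system for posterior covariances, and a sandwich argument that removes the perturbation without any high-temperature condition.

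Section \ref{sec:prior} states the assumptions and defines the information. Section \ref{sec:clt} gives the posterior limit theorem and LAN. Section \ref{sec:bvm} treats inference on the variance and the sparsity. Section \ref{sec:proofs} proves the theorems from technical lemmas, whose proofs are in the appendix. Section \ref{sec:disc} discusses what remains open.

\subsubsection*{Notation}
All limits are taken as $p\to\infty$ with $n/p\to\delta$. We write $\X_j$ for the $j$-th column of $\X$, $\|\cdot\|$ for the Euclidean norm, $\|\cdot\|_F$ for the Frobenius norm, and $\|\cdot\|_2$ for the $L^2$ norm of a random variable. The dot product and $\Cov$ are bilinear, without complex conjugation, and $\ii^2=-1$. The space $L_0^2(P)$ consists of the real square-integrable functions with mean zero under $P$. Weak convergence is written $\Rightarrow$. Constants $C$ do not depend on $p$.

\section{The Prior and the Effective Noise Level}\label{sec:prior}

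We work with random coefficients and fixed hyperparameters.

\begin{assumption}[On Data]\label{asm1}
In model \eqref{model}, $\X$, $\bbeta$ and $\bm\varepsilon$ are independent, and $\beta_1,\dots,\beta_p$ are i.i.d.\ with law $P$. The pair $(P,\sigma)$ does not depend on $p$. The law $P$ has a finite fourth moment and is not a point mass.
\end{assumption}

Our formulas are expressed through the scalar experiment
\begin{equation}\label{scalar}
W=B+Z/\sqrt\gamma,\qquad B\sim P,\quad Z\sim\cN(0,1)\text{ independent}.
\end{equation}
Let $\iota(\gamma)$ be the mutual information between $B$ and $W$, and let $\mmse(\gamma)=\E\Var(B\mid W)$.

\begin{assumption}[No First-order Transition]\label{asm2}
The function $\Phi(\gamma)=\sigma^2\gamma-\delta\log\gamma+2\iota(\gamma)$ has a unique global minimizer $\gamma_\star$ on $(0,\infty)$.
\end{assumption}

For given $(P,\sigma)$, this excludes at most countably many $\delta$. Indeed, $\min\Phi$ is concave in $\delta$, and $-\log\gamma$ is a supergradient for each minimizer $\gamma$. Other local minimizers are allowed. Since $2\iota'=\mmse$ and $\mmse'=-\E[\Var(B\mid W)^2]$ \citep{guo2011}, the conditions $\Phi'(\gamma_\star)=0$ and $\Phi''(\gamma_\star)\ge0$ read
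\begin{equation}\label{fixed}
\delta=\gamma_\star\sigma^2+\E v,\qquad \E v^2\le\delta,\qquad\text{where } v=\Var(Z\mid W).
\end{equation}
We call $1/\gamma_\star$ the effective noise level.

\begin{definition}[Information]\label{def:info}
For $\psi\in L_0^2(P)$, put
\[
\bar\psi=\E[\psi(B)\mid W],\qquad \chi=\E[\bar\psi Z^2],\qquad Q=\E\Var(Z^2\mid W).
\]
Evaluate these at $\gamma=\gamma_\star$, and let $D=2\gamma_\star\sigma^2+Q-2\E v$. For $\omega\in\R$, define
\begin{equation}\label{info}
\cI(\psi,\omega)=\E\bar\psi^2+\frac{(\chi+\gamma_\star\omega)^2}{D},\qquad
\cI_0(\psi,\omega)=\E\psi(B)^2+\frac{\delta\omega^2}{2\sigma^4},\qquad \Sigma=\cI_0-\cI.
\end{equation}
\end{definition}

Here $\psi$ is a direction in which $P$ is perturbed and $\omega$ is a direction in which $\sigma^2$ is perturbed. The form $\cI_0$ is the Fisher information, divided by $p$, that would be available if $\bbeta$ were observed.

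\begin{lemma}\label{lem:positive}
Under Assumptions \ref{asm1} and \ref{asm2}, $D\ge\gamma_\star\sigma^2$. Moreover $\cI(\psi,\omega)>0$ unless $(\psi,\omega)=0$, and $\Sigma(\psi,0)>0$ unless $\psi=0$.
\end{lemma}

For the hierarchical prior \eqref{prior}, write $\phi=(\sigma^2,\rho)$, let $P_\phi$ be the law of $\beta_j$ given $\phi$, and let $\phi_\star\in(0,\infty)\times(0,1)$ be the true value.

\begin{assumption}[On Prior]\label{asm3}\mbox{}
\begin{enumerate}[label=(\alph*)]
\item The probability density $g$ is continuous and positive at $\phi_\star$.
\item The laws $P_0$ and $P_1$ have finite eighth moments and different second moments.
\item The family $P_\phi$ is differentiable in quadratic mean at $\phi_\star$, with score $\dot\ell=(\dot\ell_1,\dot\ell_2)$.
\end{enumerate}
\end{assumption}

\begin{example}[Common Spikes and Slabs]\label{ex:priors}
Parts (b) and (c) hold if the slab is a centered Gaussian or Laplace law, and the spike is the Dirac measure at $0$ or such a law with smaller variance. Part (a) holds for an inverse-gamma prior on $\sigma^2$ and a beta prior on $\rho$.
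\end{example}

\section{Posterior Fluctuations}\label{sec:clt}

For $\psi\in L^2_0(P)$ and $\omega\in\R$, define
\begin{equation}\label{defT}
T(\psi,\omega)=\frac1{\sqrt p}\Big\{\sum_{j=1}^p\psi(\beta_j)+\frac{\omega}{2\sigma^2}\sum_{i=1}^n(\varepsilon_i^2-1)\Big\},\qquad S(\psi,\omega)=\E[T(\psi,\omega)\mid\X,\Y].
\end{equation}
Our main result describes the posterior law of $T$ when $(P,\sigma)$ is known.

\begin{theorem}[Posterior Normality]\label{thm1}
Suppose Assumptions \ref{asm1} and \ref{asm2} hold. For all $\psi\in L_0^2(P)$ and $\omega,t\in\R$,
\[
\E\big[e^{\ii t(T-S)}\mid\X,\Y\big]\to e^{-t^2\Sigma(\psi,\omega)/2}\quad\text{and}\quad\Var(T\mid\X,\Y)\to\Sigma(\psi,\omega)\qquad\text{in }L^1.
\]
Moreover, $S\Rightarrow\cN(0,\cI(\psi,\omega))$.
\end{theorem}

\begin{example}[Model Size]\label{ex:size}
Take a Dirac spike, a continuous slab and $\psi(b)=1\{b\ne0\}-\rho$. Put $\pi_1=\Prob(B\neq0\mid W)$. The posterior of $|\xi|$ is asymptotically normal, with variance equal to $p$ times
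\[
\E[\pi_1(1-\pi_1)]-\frac{\{\E[\pi_1(Z^2-1)]\}^2}{D}.
\]
The first term is the variance under the product of the limiting posterior marginals. Thus even a mean-field approximation with exact marginals overstates the uncertainty in $|\xi|$, unless the second term vanishes.
\end{example}

The statistic $T$ is the score of the experiment in which $\bbeta$ is observed. Theorem \ref{thm1} therefore determines the local structure of the actual experiment.

\begin{theorem}[Local Asymptotic Normality]\label{thm2}
Suppose Assumptions \ref{asm1} and \ref{asm2} hold. Let $\sigma_p^2=\sigma^2+\omega/\sqrt p$, and let $P_p$ be probability laws with
\[
\int\Big\{\sqrt p\,\big(dP_p^{1/2}-dP^{1/2}\big)-\tfrac12\psi\,dP^{1/2}\Big\}^2\to0 .
\]
Let $\cL$ be the likelihood ratio of $(P_p,\sigma_p)$ against $(P,\sigma)$ based on $(\X,\Y)$. Then, under $(P,\sigma)$,
\[
\log\cL=S(\psi,\omega)-\tfrac12\cI(\psi,\omega)+o_\Prob(1).
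\]
\end{theorem}

The first term of $\cI$ in \eqref{info} is the Fisher information of the sequence model \eqref{scalar} at the effective noise level. The second is a square of one linear form. Locally, the regression is therefore as informative as $p$ independent copies of $W$ together with a single further Gaussian observation. That observation carries all the information about $\sigma^2$.

\begin{example}[Gaussian Coefficients]\label{ex:gauss}
If $P=\cN(0,m_2)$, then $v=\gamma_\star m_2/(1+\gamma_\star m_2)$ is constant, and $\cI(0,1)=\gamma_\star^2/\{2(\delta-v^2)\}$. In this case the likelihood is explicit, and the value agrees with the limit of $(2p)^{-1}\tr(m_2\X\X^\top+\sigma^2\mathbf I_n)^{-2}$.
\end{example}

\section{Inference on the Variance and the Sparsity}\label{sec:bvm}

We now let the hyperparameters be unknown. Take $P=P_{\phi_\star}$ and $\sigma=\sigma_\star$ in the definitions above. Define a vector $\bS$ and a symmetric $2\times2$ matrix $\bJ$ by
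\[
h\cdot\bS=S(h\cdot\dot\ell,h_1),\qquad h^\top\bJ h=\cI(h\cdot\dot\ell,h_1),\qquad h\in\R^2.
\]
Since $P_0\neq P_1$, we have $\dot\ell_2\ne0$, and $\bJ$ is positive definite by Lemma \ref{lem:positive}. Let $\Pi(\cdot\mid\X,\Y)$ be the posterior under the prior \eqref{prior}.

\begin{theorem}[Bernstein--von Mises]\label{thm3}
Suppose the data are generated with hyperparameter $\phi_\star$, and Assumptions \ref{asm1}--\ref{asm3} hold.
\begin{enumerate}[label=(\alph*)]
\item We have $\bS\Rightarrow\cN(0,\bJ)$ and
\[
\big\|\Pi\big(\sqrt p\,(\phi-\phi_\star)\in\cdot\mid\X,\Y\big)-\cN(\bJ^{-1}\bS,\bJ^{-1})\big\|_{\rm TV}\to0\quad\text{in probability}.
\]
\item Let $\psi\in L_0^2(P)$ be non-zero. Define $c\in\R^2$ by
\[
\Sigma(\psi+h\cdot\dot\ell,h_1)=\Sigma(\psi,0)+2c\cdot h+\Sigma(h\cdot\dot\ell,h_1).
\]
Then
\[
T(\psi,0)-S(\psi,0)-c^\top\bJ^{-1}\bS\ \Rightarrow\ \cN\big(0,\ \Sigma(\psi,0)+c^\top\bJ^{-1}c\big).
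\]
This holds both under the sampling distribution and, in probability, under $\Pi(\cdot\mid\X,\Y)$.
\end{enumerate}
\end{theorem}

It follows that equal-tailed credible intervals have asymptotically exact coverage for $\sigma^2$ and for $\rho$. The same holds for realized sums such as $\|\bbeta\|^2$ and, with a Dirac spike and a continuous slab, the model size. The posterior medians of $\sigma^2$ and $\rho$ attain the information bound $\bJ^{-1}/p$. In particular, the posterior locates $\sigma^2$ at the parametric rate although it does not contract around $\bbeta$.

Our last theorem gives the efficiency bound for $\sigma^2$ when nothing is known about $P$. It is stated for deterministic coefficients. Put
\begin{equation}\label{V}
V(\gamma)=\frac{2(1-\delta+2\gamma\sigma^2)}{\gamma^2}.
\end{equation}

\begin{theorem}[Efficiency Bound for the Variance]\label{thm4}
Suppose Assumptions \ref{asm1} and \ref{asm2} hold, and $P$ has a non-zero absolutely continuous part. Then
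\[
\inf_{\psi\in L_0^2(P)}\cI(\psi,1)=1/V(\gamma_\star).
\]
Consequently, for every $\eta>0$ and every sequence of estimators $\widehat\sigma^2$,
\[
\liminf_{p\to\infty}\ \sup_{\bbeta,\tilde\sigma}\ p\,\E_{\bbeta,\tilde\sigma}(\widehat\sigma^2-\tilde\sigma^2)^2\ \ge\ V(\gamma_\star).
\]
The supremum is over $|\tilde\sigma-\sigma|\le\eta$ and over deterministic $\bbeta$ whose empirical distribution is within $2$-Wasserstein distance $\eta$ of $P$.
\end{theorem}

The bound depends on $P$ only through the effective noise level, that is, through the Bayes risk of estimating $\bbeta$.

\begin{example}[Gain over Gaussian Random Effects]\label{ex:gain}
Let $\gamma_G$ be the value of $\gamma_\star$ for the centered Gaussian law with the same second moment as $P$. Then $V(\gamma_G)$ is the information bound for $\sigma^2$ in the Gaussian random-effects model with unknown signal variance. If $P=P_{\phi_\star}$ is not a centered Gaussian law, then
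\[
(\bJ^{-1})_{11}\le V(\gamma_\star)<V(\gamma_G).
\]
So a correctly specified spike-and-slab posterior estimates $\sigma^2$ strictly better than is possible under Gaussian random effects of the same strength.
\end{example}

\section{Proofs of Theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm1}}

We have $\|T(\psi,\omega)-T(\psi',\omega)\|_2=\|\psi-\psi'\|_{L^2(P)}$, and $\Sigma$ is continuous in $\psi$. So we may assume that $\psi$ is bounded. The plan is to prove the theorem for two nearby experiments, one more informative and one less informative than \eqref{model}, and then to squeeze.

\paragraph{A family of experiments.}
Extend $(\X_j,\beta_j)$ to an infinite i.i.d.\ sequence, and let $N_\tau$ be an independent standard Brownian motion in $\R^n$. For $r\le2p$ and $\tau\in[\sigma^2/2,2\sigma^2]$, \emph{system $(r,\tau)$} has the response
\[
\Y_{r,\tau}=\sum_{j\le r}\beta_j\X_j+N_\tau .
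\]
Let $\cD_{r,\tau}$ be the $\sigma$-field generated by $\Y_{r,\tau}$, all the columns, the $\beta_j$ with $j>r$, and the increments of $N$ after time $\tau$. These $\sigma$-fields grow as $r$ and $\tau$ decrease. Conditioning $(\beta_1,\dots,\beta_r,N_\tau)$ on $\cD_{r,\tau}$ gives the posterior of system $(r,\tau)$. Model \eqref{model} is system $(p,\sigma^2)$.

Within one system, write $\cD=\cD_{r,\tau}$ and $\av{\cdot}=\E[\,\cdot\mid\cD]$. Put
\[
u=N_\tau/\tau,\qquad \bar u=\av u,\qquad w=u-\bar u,\qquad \Xi=\av{ww^\top},\qquad R=\frac{\|u\|^2-n/\tau}{\sqrt p}.
\]
For $t\in[0,1]$, put
\[
T_{r,\tau}=\frac1{\sqrt p}\sum_{j\le r}\psi(\beta_j)+\frac\omega2R,\qquad G=e^{\ii tT_{r,\tau}},\qquad k=k_{r,\tau}(t)=\av G .
\]
The fourth moments of $T_{r,\tau}$ are bounded. The symbol $\nabla$ denotes the gradient in the response, with the design and the coefficients held fixed. The first two lemmas control most systems.

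\begin{lemma}\label{lem:average}
Uniformly in $r\le2p$ and $t\in[0,1]$,
\[
\int_{\sigma^2/2}^{2\sigma^2}\big(p^{-1}\E\|\Xi\|_F^2+\E\|\nabla k\|^2\big)\,d\tau\le C .
\]
Moreover, $\E\big|\E[G\mid\cD,\beta_r]-k\big|^2=\E|k_{r-1,\tau}|^2-\E|k_{r,\tau}|^2$.
\end{lemma}

\begin{lemma}\label{lem:conc}
Fix $(\alpha,\tau)$ such that $\Phi_{\alpha,\tau}(\gamma)=\tau\gamma-\delta\log\gamma+2\alpha\iota(\gamma)$ has a unique minimizer $\gamma(\alpha,\tau)$. If $r=\alpha p+O(1)$, then $\|\bar u\|^2/p\to\gamma(\alpha,\tau)$ in $L^1$.
\end{lemma}

Call a sequence $(r,\tau,t)$, indexed by $p$, \emph{regular} with limit $(\alpha,\tau_0,\gamma)\in(0,\infty)^3$ if $r/p\to\alpha$, $\tau\to\tau_0$, and the following hold:
\begin{enumerate}[label=(R\arabic*)]
\item $\E\|\Xi\|_F^2=O(p)$ and $\E\|\nabla k\|^2=O(1)$ in both systems $(r,\tau)$ and $(r-1,\tau)$;
\item $\|\bar u\|^2/p\to\gamma$ in $L^1$ in both of these systems;
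\item $\E|k_{r-1,\tau}|^2-\E|k_{r,\tau}|^2=O(1/p)$.
\end{enumerate}

\paragraph{A closed linear system.}
Fix $l\in\{1,2\}$ and let $q=\bar k|k|^{2l-2}$, where $\bar k$ is the complex conjugate of $k$. Along a regular sequence, put $U=\delta/\tau_0-\gamma$ and
\begin{gather*}
\Lambda_0=\E[qk],\qquad \Lambda_1=\E[q\Cov(R,G\mid\cD)],\qquad \Lambda_2=p^{-1/2}\,\E[q\Cov(\bar u\cdot u,G\mid\cD)],\\
\Lambda=\frac{\ii t\omega\gamma}{\tau}\Lambda_0-\Lambda_2 .
\end{gather*}
Scalar quantities are now evaluated at this $\gamma$, and $\mu=\E[Z\mid W]$.

\begin{lemma}\label{lem:stein}
Along a regular sequence, in both systems,
\[
\E\Var(\bar u\cdot u\mid\cD)+\E\Var(\|w\|^2\mid\cD)=O(p),\qquad \Lambda_1-\Lambda_2=\frac{\ii t\omega U}{\tau}\Lambda_0+o(1).
\]
\end{lemma}

\begin{lemma}\label{lem:cavity}
Let either $(f,\varrho,\varrho_\infty)=(\psi,1,1)$, or $f(b)=b$, $\varrho=\X_r\cdot\bar u$ and $\varrho_\infty=\sqrt\gamma\mu$. Along a regular sequence,
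\begin{align*}
\sqrt p\,\E\big[q\varrho\Cov(f(\beta_r),G\mid\cD)\big]
&=\ii t\Lambda_0\,\E\big[\varrho_\infty\Cov(f(B),\psi(B)\mid W)\big]\\
&\quad+\frac{\Lambda}{2\gamma}\,\E\big[\varrho_\infty\Cov(f(B),Z^2\mid W)\big]+o(1).
\end{align*}
\end{lemma}

\begin{lemma}\label{lem:scalar}
For every $\gamma>0$,
\begin{gather*}
\E\Cov(\psi(B),Z^2\mid W)=\E[\mu\Cov(Z,\psi(B)\mid W)]=-\chi,\\
\E[\mu\Cov(Z,Z^2\mid W)]=Q-2\E v .
\end{gather*}
\end{lemma}

Since $\tau u=\Y_{r,\tau}-\sum_{j\le r}\beta_j\X_j$, we have
\[
\tau\Cov(\bar u\cdot u,G\mid\cD)=-\sum_{j\le r}(\X_j\cdot\bar u)\Cov(\beta_j,G\mid\cD).
\]
The columns are exchangeable, and $\sqrt\gamma B=\sqrt\gamma W-Z$. Hence the second case of Lemma \ref{lem:cavity} and Lemma \ref{lem:scalar} give
\[
\tau\Lambda_2=-\alpha\Big\{\ii t\Lambda_0\chi-\frac{\Lambda}{2\gamma}(Q-2\E v)\Big\}+o(1).
\]
Substituting $\tau\Lambda_2=\ii t\omega\gamma\Lambda_0-\tau\Lambda$ yields
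\begin{equation}\label{solve}
\frac{\Lambda}{2\gamma}\,D'=\ii t\Lambda_0(\alpha\chi+\gamma\omega)+o(1),\qquad D'=2\gamma\tau_0+\alpha(Q-2\E v).
\end{equation}
By Lemma \ref{lem:stein}, $\Lambda_1=\ii t\omega\delta\Lambda_0/\tau^2-\Lambda+o(1)$. Together with the first case of Lemma \ref{lem:cavity}, this gives
\[
\E[q\Cov(T_{r,\tau},G\mid\cD)]=\alpha\Big\{\ii t\Lambda_0\E\Var(\psi(B)\mid W)-\frac{\Lambda\chi}{2\gamma}\Big\}+\frac\omega2\Big\{\frac{\ii t\omega\delta}{\tau^2}\Lambda_0-\Lambda\Big\}+o(1).
\]
If $D'>0$, we eliminate $\Lambda$ by \eqref{solve} and obtain
\begin{equation}\label{steineq}
\E[q\Cov(T_{r,\tau},G\mid\cD)]=\ii t\,\Sigma'\Lambda_0+o(1),
\end{equation}
where
\[
\Sigma'=\alpha\,\E\Var(\psi(B)\mid W)+\frac{\delta\omega^2}{2\tau_0^2}-\frac{(\alpha\chi+\gamma\omega)^2}{D'} .
\]
The numbers $D'$ and $\Sigma'$ are continuous in $(\alpha,\tau_0,\gamma)$ near $(1,\sigma^2,\gamma_\star)$, where they equal $D>0$ and $\Sigma$.

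\paragraph{Two good systems.}
Fix a small $\eta>0$, and let $(\alpha,\tau)$ range over one of the boxes
\[
\mathcal B_+=[1-2\eta,1-\eta]\times[\sigma^2-2\eta,\sigma^2-\eta],\qquad \mathcal B_-=[1+\eta,1+2\eta]\times[\sigma^2+\eta,\sigma^2+2\eta],
\]
with $r=\lfloor\alpha p\rfloor$. Let $c_p(\alpha,\tau,t)$ be the sum of $p^{-1}\E\|\Xi\|_F^2+\E\|\nabla k\|^2$ over the two systems in (R1), plus $p$ times the non-negative difference in (R3). By Lemma \ref{lem:average}, and because the differences in (R3) telescope in $r$, the integral of $c_p$ over $\mathcal B_\pm\times[0,1]$ is bounded.

For each $\alpha$, the minimizer of $\Phi_{\alpha,\tau}$ is unique for all but countably many $\tau$. By Lemma \ref{lem:conc} and bounded convergence, $\E\big|\|\bar u\|^2/p-\gamma(\alpha,\tau)\big|$ therefore tends to zero in $L^1(\mathcal B_\pm)$, in both systems.

By Markov's inequality we can choose $(\alpha_p,\tau_p)$ in the box so that this error tends to zero and $\int_0^1c_p(\alpha_p,\tau_p,t)\,dt\le C_\eta$. Given any subsequence, pass to a further one along which $(\alpha_p,\tau_p,\gamma(\alpha_p,\tau_p))$ converges, say to $(\alpha,\tau_0,\gamma)$. Then $\gamma$ minimizes $\Phi_{\alpha,\tau_0}$. By Assumption \ref{asm2}, $\gamma=\gamma_\star+o_\eta(1)$, where $o_\eta(1)$ tends to zero with $\eta$. So $D'>0$ for small $\eta$, and $\Sigma'=\Sigma+o_\eta(1)$.

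Any choice of $t_p$ with $c_p(\alpha_p,\tau_p,t_p)\le K$ gives a regular sequence. Hence \eqref{steineq} holds uniformly over such $t$. The remaining $t$ have measure at most $C_\eta/K$, and both sides of \eqref{steineq} are bounded. Therefore \eqref{steineq} holds in $L^1[0,1]$.

The variable $q\av{T_{r,\tau}}k$ is real, and $\Lambda_0=\E|k|^{2l}$. It follows that
\[
\frac{d}{dt}\E|k|^{2l}=2l\,\mathrm{Re}\big(\ii\,\E[q\Cov(T_{r,\tau},G\mid\cD)]\big)=-2lt\,\Sigma'\,\E|k|^{2l}+o(1)\quad\text{in }L^1[0,1].
\]
Thus $\E|k(t)|^{2l}\to e^{-lt^2\Sigma'}$ for $l=1,2$. Consequently $|k(t)|^2\to e^{-t^2\Sigma'}$ in $L^2$, for each $t\in[0,1]$.

The posterior laws of $T_{r,\tau}-\av{T_{r,\tau}}$ have fourth moments with bounded expectation, so they form a tight sequence of random measures. Let $\nu$ be a limit in distribution. Almost surely, $\nu$ has mean zero and $|\hat\nu(t)|^2=e^{-t^2\Sigma'}$ on $[-1,1]$. The symmetrization of $\nu$ then has the moments of $\cN(0,2\Sigma')$ and so equals this law. By Cram\'er's decomposition theorem, $\nu=\cN(0,\Sigma')$. Hence these posterior laws converge weakly in probability to $\cN(0,\Sigma')$, and their variances converge to $\Sigma'$ in $L^1$.

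\paragraph{The sandwich.}
Use the subscripts $\pm$ for the two systems just chosen, and put $S_\pm=\E[T_\pm\mid\cD_\pm]$. Then $\cD_-\subset\cD_{p,\sigma^2}\subset\cD_+$. For $\tau\le\tau'$, the covariance of the variables $R$ at the times $\tau$ and $\tau'$ is $2n/(p\tau'^2)$. This gives $\|T_\pm-T\|_2\le C\sqrt\eta+o(1)$, and therefore
\[
\|T-\E[T\mid\cD_\pm]\|_2^2=\Sigma+o_\eta(1)+o(1).
\]
By Pythagoras' theorem,
\[
\|\E[T\mid\cD_+]-S\|_2^2\le\|T-\E[T\mid\cD_-]\|_2^2-\|T-\E[T\mid\cD_+]\|_2^2=o_\eta(1)+o(1).
\]
Hence $\|(T-S)-(T_+-S_+)\|_2=o_\eta(1)+o(1)$. Conditioning first on $\cD_+$, we get for every $t\in\R$
\[
\E\big|\E[e^{\ii t(T-S)}\mid\X,\Y]-e^{-t^2\Sigma/2}\big|\le o_\eta(1)+o(1).
\]
The original subsequence and $\eta$ were arbitrary, so the first assertion follows. The convergence of the variance follows from the fourth moment bound. Finally, $T\Rightarrow\cN(0,\cI_0)$ and $\E e^{\ii tT}=e^{-t^2\Sigma/2}\,\E e^{\ii tS}+o(1)$. So $S\Rightarrow\cN(0,\cI)$. \qed

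\subsection{Proof of Theorem \ref{thm2}}

Let $\cL_0$ be the likelihood ratio based on $(\bbeta,\X,\Y)$. Classical LAN for independent observations \citep[Theorem 7.2 and Lemma 25.14]{vaart1998} gives $\log\cL_0=T-\cI_0/2+o_\Prob(1)$. The limit law of $\cL_0$ has mean one and $\E\cL_0\le1$. So $\E\cL_0\to1$, and $\cL_0$ is uniformly integrable. We have $\cL\ge\E[\cL_0\mid\X,\Y]$, and the difference has mean $1-\E\cL_0\to0$. In particular, $\cL$ is uniformly integrable.

By Theorem \ref{thm1} and the tightness of $S$, for every $K$,
\[
\E[\cL_0\wedge K\mid\X,\Y]=F_K(S)+o_\Prob(1),\qquad F_K(x)=\E\big[e^{x+\sqrt\Sigma Z-\cI_0/2}\wedge K\big].
\]
As $K\to\infty$, $F_K(x)$ converges to $e^{x-\cI/2}$ locally uniformly, and $\limsup_p\E(\cL_0-K)_+\to0$. Hence $\cL=e^{S-\cI/2}+o_\Prob(1)$. \qed

\subsection{Proof of Theorem \ref{thm3}}

We need a preliminary estimator. The following one is a version of the moment estimator of \citet{dicker2014}.

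\begin{lemma}\label{lem:test}
Suppose Assumption \ref{asm3}(b) holds, and put $m(\phi)=(\sigma^2,\E_\phi\beta_1^2)$. There is a statistic $\widehat m$ such that $\E_\phi\|\widehat m-m(\phi)\|^4\le C\sigma^8/p^2$ for all $\phi$. Moreover, $\|m(\phi)-m(\phi_\star)\|\ge c_0\min(\|\phi-\phi_\star\|,1)$ for some $c_0>0$.
\end{lemma}

\noindent\textit{Part (a).} The convergence of $\bS$ follows from Theorem \ref{thm1} and the Cram\'er--Wold device. Let $\cL(h)$ be the likelihood ratio of $\phi=\phi_\star+h/\sqrt p$ against $\phi_\star$. The posterior density of $h$ is proportional to $\cL(h)g(\phi)$.

For fixed $h$ and $K'$, Theorem \ref{thm2} and uniform integrability show that
\[
\E\Big[\big|\cL(h)-e^{h\cdot\bS-h^\top\bJ h/2}\big|\,1\{\|\bS\|\le K'\}\Big]\to0 .
\]
These expectations are bounded locally uniformly in $h$. So, for every $K$,
\begin{equation}\label{local}
\int_{\|h\|\le K}\big|\cL(h)g(\phi)-g(\phi_\star)e^{h\cdot\bS-h^\top\bJ h/2}\big|\,dh\to0\quad\text{in probability}.
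\end{equation}

For the tails, let $A=\{\sqrt p\,\|\widehat m-m(\phi_\star)\|\le c_0K/2\}$. Then $\Prob_{\phi_\star}(A^c)\le C/K^4$. If $\|h\|>K$ and $p>K^2$, Lemma \ref{lem:test} gives
\[
\Prob_\phi(A)\le\frac{C\sigma^8}{p^2\|m(\phi)-m(\phi_\star)\|^4}\le\frac{C}{p^2\min(\|\phi-\phi_\star\|,1)^4}.
\]
For large $\sigma$, the second inequality uses $\|m(\phi)-m(\phi_\star)\|\ge\sigma^2/2$. Since $g$ is bounded near $\phi_\star$ and $\int g(\phi)\,dh=p$,
\begin{equation}\label{tail}
\E\Big[1_A\int_{\|h\|>K}\cL(h)g(\phi)\,dh\Big]\le C\int_{\|h\|>K}\|h\|^{-4}dh+\frac Cp\le\frac C{K^2}+\frac Cp .
\end{equation}
Letting $p\to\infty$ and then $K\to\infty$ in \eqref{local} and \eqref{tail} proves part (a).

\medskip
\noindent\textit{Part (b).} Write $T^\circ=T(\psi,0)-S(\psi,0)$, and fix $h$. By Theorem \ref{thm1} and the Cram\'er--Wold device, $T^\circ$ and $T(h\cdot\dot\ell,h_1)-h\cdot\bS$ are asymptotically jointly normal given $(\X,\Y)$, with covariance $c\cdot h$. For bounded continuous $F$, the truncation argument in the proof of Theorem \ref{thm2} then gives
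\[
\cL(h)\,\E_\phi[F(T^\circ)\mid\X,\Y]=e^{h\cdot\bS-h^\top\bJ h/2}\,\E F\big(c\cdot h+\Sigma(\psi,0)^{1/2}Z\big)+o_\Prob(1).
\]
Integrate over $h$ as in \eqref{local} and \eqref{tail}. The posterior law of $T^\circ$ is asymptotically that of $c\cdot h+\Sigma(\psi,0)^{1/2}Z$, with $h\sim\cN(\bJ^{-1}\bS,\bJ^{-1})$ independent of $Z$. This is the posterior statement. Under the sampling distribution, Theorem \ref{thm1} shows that $(T^\circ,\bS)$ converges to a pair of independent normal variables with variances $\Sigma(\psi,0)$ and $\bJ$. This gives the same limit. \qed

\subsection{Proof of Theorem \ref{thm4}}

We first show that the functions $\bar\psi$ are dense among the centered square-integrable functions of $W$. If $f(W)$ is centered and orthogonal to every $\bar\psi$, then $\E[f(W)\mid B]=0$ almost surely. So the Laplace transform $b\mapsto\int f(y)e^{\gamma_\star by-\gamma_\star y^2/2}dy$ converges absolutely and vanishes on a set of positive Lebesgue measure. By analyticity it vanishes on an interval, and hence $f=0$.

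Put $\zeta=\E[Z^2\mid W]-1$, so that $\E\zeta^2=2-Q$ and $\chi=\E[\bar\psi\zeta]$. Then
\begin{equation}\label{minimize}
\inf_\psi\cI(\psi,1)=\min_f\Big\{\E f^2+\frac{(\E[f\zeta]+\gamma_\star)^2}D\Big\}=\frac{\gamma_\star^2}{D+2-Q}=\frac{\gamma_\star^2}{2(1+\gamma_\star\sigma^2-\E v)},
\end{equation}
and the minimum is attained at a multiple of $\zeta$. By \eqref{fixed}, this equals $1/V(\gamma_\star)$.

For bounded $\psi$, consider the submodel with coefficient law $(1+h\psi/\sqrt p)P$ and noise variance $\sigma^2+h/\sqrt p$. By Theorem \ref{thm2}, it is LAN with information $\cI(\psi,1)$. Apply the local asymptotic minimax theorem \citep[Theorem 8.11]{vaart1998} with the loss $x^2\wedge K$. It gives the lower bound $\E[(Z^2/\cI(\psi,1))\wedge K]$ for the supremum, over finite sets of $h$, of the limiting maximal risk.

For each $h$, the risk is an average over $\bbeta$ of risks with deterministic coefficients. The empirical distribution of $\bbeta$ is within distance $\eta$ of $P$ with probability tending to one, and the loss is bounded. So the same lower bound applies to the supremum in the theorem. Let $K\to\infty$ and optimize over bounded $\psi$. \qed

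\section{Discussion}\label{sec:disc}

We have determined the posterior fluctuations and the Fisher information of Bayesian linear regression in the proportional regime. The spike-and-slab posterior neither contracts nor selects a model there, yet it gives calibrated and efficient inference on aggregate quantities.

Three limitations should be noted. The design is i.i.d.\ Gaussian. Theorem \ref{thm3} is frequentist in the hyperparameters, but it assumes that the coefficients are drawn from a member of the prior family. Theorem \ref{thm4} identifies the semiparametric information and gives a lower bound, but we have not constructed an estimator that attains it adaptively over all $P$. It would also be interesting to know the smallest variance achievable in polynomial time when $\Phi$ has several local minimizers.

\begin{thebibliography}{99}\small
\bibitem[Barbier et al.(2019)]{barbier2019} Barbier, J., Krzakala, F., Macris, N., Miolane, L. and Zdeborov\'a, L. (2019). Optimal errors and phase transitions in high-dimensional generalized linear models. \emph{Proc. Natl. Acad. Sci.} \textbf{116}, 5451--5460.
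\bibitem[Bayati et al.(2013)]{bayati2013} Bayati, M., Erdogdu, M. A. and Montanari, A. (2013). Estimating LASSO risk and noise level. \emph{Advances in Neural Information Processing Systems} \textbf{26}.
\bibitem[Bellec and Zhang(2021)]{bellec2021} Bellec, P. C. and Zhang, C.-H. (2021). Second-order Stein: SURE for SURE and other applications in high-dimensional inference. \emph{Ann. Statist.} \textbf{49}, 1864--1903.
\bibitem[Castillo et al.(2015)]{castillo2015} Castillo, I., Schmidt-Hieber, J. and van der Vaart, A. (2015). Bayesian linear regression with sparse priors. \emph{Ann. Statist.} \textbf{43}, 1986--2018.
\bibitem[Celentano et al.(2023)]{celentano2023} Celentano, M., Fan, Z., Lin, L. and Mei, S. (2023). Mean-field variational inference with the TAP free energy: geometric and statistical properties in linear models. arXiv:2311.08442.
\bibitem[Diaconis and Freedman(1984)]{diaconis1984} Diaconis, P. and Freedman, D. (1984). Asymptotics of graphical projection pursuit. \emph{Ann. Statist.} \textbf{12}, 793--815.
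\bibitem[Dicker(2014)]{dicker2014} Dicker, L. H. (2014). Variance estimation in high-dimensional linear models. \emph{Biometrika} \textbf{101}, 269--284.
\bibitem[Dicker and Erdogdu(2016)]{dicker2016} Dicker, L. H. and Erdogdu, M. A. (2016). Maximum likelihood for variance estimation in high-dimensional linear models. \emph{Proc. AISTATS}.
\bibitem[Fan et al.(2023)]{fan2023} Fan, Z., Guan, L., Shen, Y. and Wu, Y. (2023). Gradient flows for empirical Bayes in high-dimensional linear models. Preprint.
\bibitem[Fan et al.(2025)]{fan2025} Fan, Z., Ko, J., Loureiro, B., Lu, Y. M. and Shen, Y. (2025). Dynamical mean-field analysis of adaptive Langevin diffusions: replica-symmetric fixed point and empirical Bayes. Preprint.
\bibitem[Guan and Stephens(2011)]{guan2011} Guan, Y. and Stephens, M. (2011). Bayesian variable selection regression for genome-wide association studies and other large-scale problems. \emph{Ann. Appl. Stat.} \textbf{5}, 1780--1815.
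\bibitem[Guerra and Toninelli(2002)]{guerra2002} Guerra, F. and Toninelli, F. L. (2002). Central limit theorem for fluctuations in the high temperature region of the Sherrington--Kirkpatrick spin glass model. \emph{J. Math. Phys.} \textbf{43}, 6224--6237.
\bibitem[Guo et al.(2011)]{guo2011} Guo, D., Wu, Y., Shamai, S. and Verd\'u, S. (2011). Estimation in Gaussian noise: properties of the minimum mean-square error. \emph{IEEE Trans. Inform. Theory} \textbf{57}, 2371--2385.
\bibitem[Janson et al.(2017)]{janson2017} Janson, L., Barber, R. F. and Cand\`es, E. (2017). EigenPrism: inference for high dimensional signal-to-noise ratios. \emph{J. R. Stat. Soc. B} \textbf{79}, 1037--1065.
\bibitem[Jiang and Sun(2019)]{jiang2019} Jiang, B. and Sun, Q. (2019). Bayesian high-dimensional linear regression with generic spike-and-slab priors. arXiv preprint.
\bibitem[Jiang et al.(2016)]{jiang2016} Jiang, J., Li, C., Paul, D., Yang, C. and Zhao, H. (2016). On high-dimensional misspecified mixed model analysis in genome-wide association study. \emph{Ann. Statist.} \textbf{44}, 2127--2160.
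\bibitem[Le Cam and Yang(1988)]{lecam1988} Le Cam, L. and Yang, G. L. (1988). On the preservation of local asymptotic normality under information loss. \emph{Ann. Statist.} \textbf{16}, 483--520.
\bibitem[Lee and Deb(2026)]{lee2026} Lee, S. and Deb, N. (2026). Parametric mean-field empirical Bayes in high-dimensional linear regression. Preprint.
\bibitem[Lee et al.(2025)]{lee2025} Lee, S., Deb, N. and Mukherjee, S. (2025). CLT in high-dimensional Bayesian linear regression with low SNR. arXiv:2507.23285.
\bibitem[Li and Lu(2026)]{li2026} Li, H. and Lu, X. (2026). Bernstein--von Mises theorem for sparse generalized linear models. arXiv:2605.27137.
\bibitem[Louis(1982)]{louis1982} Louis, T. A. (1982). Finding the observed information matrix when using the EM algorithm. \emph{J. R. Stat. Soc. B} \textbf{44}, 226--233.
\bibitem[Montanari(2008)]{montanari2008} Montanari, A. (2008). Estimating random variables from random sparse observations. \emph{Eur. Trans. Telecommun.} \textbf{19}, 385--403.
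\bibitem[Mukherjee et al.(2023)]{mukherjee2023} Mukherjee, S., Sen, B. and Sen, S. (2023). A mean field approach to empirical Bayes estimation in high-dimensional linear regression. Preprint.
\bibitem[Narisetty and He(2014)]{narisetty2014} Narisetty, N. N. and He, X. (2014). Bayesian variable selection with shrinking and diffusing priors. \emph{Ann. Statist.} \textbf{42}, 789--817.
\bibitem[Reeves and Pfister(2019)]{reeves2019} Reeves, G. and Pfister, H. D. (2019). The replica-symmetric prediction for random linear estimation with Gaussian matrices is exact. \emph{IEEE Trans. Inform. Theory} \textbf{65}, 2252--2283.
\bibitem[S\'aenz and Sur(2026)]{saenz2026} S\'aenz, M. and Sur, P. (2026). Characterizing finite-dimensional posterior marginals in high-dimensional GLMs via leave-one-out. arXiv:2601.00091.
\bibitem[Talagrand(2011)]{talagrand2011} Talagrand, M. (2011). \emph{Mean Field Models for Spin Glasses, Volume I}. Springer.
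\bibitem[van der Vaart(1998)]{vaart1998} van der Vaart, A. W. (1998). \emph{Asymptotic Statistics}. Cambridge University Press.
\bibitem[Zhou et al.(2013)]{zhou2013} Zhou, X., Carbonetto, P. and Stephens, M. (2013). Polygenic modeling with Bayesian sparse linear mixed models. \emph{PLoS Genetics} \textbf{9}, e1003264.
\end{thebibliography}

\newpage
\appendix
\renewcommand{\thesection}{S.\arabic{section}}
\setcounter{lemma}{0}\renewcommand{\thelemma}{S.\arabic{lemma}}
\setcounter{equation}{0}\renewcommand{\theequation}{S.\arabic{equation}}
\noindent{\bf\LARGE Appendix}

\section{Proofs for Examples \ref{ex:priors}, \ref{ex:gauss} and \ref{ex:gain}}

\begin{proof}[Proof for Example \ref{ex:priors}]
The Bernoulli family and the Gaussian and Laplace scale families are differentiable in quadratic mean, and the Dirac measure at $0$ is scale invariant. So the joint law of $(1\{j\in\xi\},\beta_j)$ is differentiable in quadratic mean. This property is preserved under marginalization \citep{lecam1988}. The other claims are immediate.
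\end{proof}

\begin{proof}[Proof for Example \ref{ex:gauss}]
Given $W$, the variable $Z$ is $\cN(\mu,v)$, and $\E\mu^2=1-v$. So $Q=4v-2v^2$, and \eqref{fixed} gives $D=2(\delta-v^2)$. By the Marchenko--Pastur law, $p^{-1}\tr(m_2\X\X^\top+\sigma^2\mathbf I_n)^{-1}$ converges to the solution $\gamma_\star$ of $\delta=\gamma\sigma^2+\gamma m_2/(1+\gamma m_2)$. Differentiating in $\sigma^2$ shows that $p^{-1}\tr(m_2\X\X^\top+\sigma^2\mathbf I_n)^{-2}\to\gamma_\star^2/(\delta-v^2)$.
\end{proof}

\begin{proof}[Proof for Example \ref{ex:gain}]
The minimum over $f$ in \eqref{minimize} is a lower bound for $\cI(\psi,1)$ for every $P$. Therefore
\[
1/(\bJ^{-1})_{11}=\min_{h_2}\cI(\dot\ell_1+h_2\dot\ell_2,1)\ge1/V(\gamma_\star).
\]
For Gaussian $P$, the score of the signal variance has $\bar\psi$ proportional to $\zeta$, so it attains that minimum.

If $P$ is not a centered Gaussian law, then $\mmse(\gamma)<m_2/(1+\gamma m_2)$ with $m_2=\E B^2$. By \eqref{fixed}, this forces $\gamma_\star>\gamma_G$. Finally, $V'(\gamma)=-4(1-\delta+\gamma\sigma^2)/\gamma^3$. This is negative for $\gamma\ge\gamma_G$, because $1-\delta+\gamma_G\sigma^2=1/(1+\gamma_Gm_2)$.
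\end{proof}

\section{Proofs of Technical Lemmas}

In system $(r,\tau)$, let $\cZ_\tau(y)$ be the density of the response given the design. It is a Gaussian mixture, and
\begin{equation}\label{tweedie}
\bar u=-\nabla\log\cZ_\tau,\qquad \nabla\bar u=\mathbf I_n/\tau-\Xi,\qquad \Delta\cZ_\tau/\cZ_\tau=\av{\|u\|^2}-n/\tau .
\end{equation}
By Jensen's inequality, the posterior moments of $u$ grow at most polynomially in $y$ for a fixed design. Their expectations are moments of a Gaussian vector. The same holds for $Z$ in \eqref{scalar}. These facts justify the differentiations and integrations by parts below.

\begin{proof}[Proof of Lemma \ref{lem:positive}]
With $B$ fixed, the derivative of $Z-\mu$ with respect to $Z$ is $v$. Put $H=Z(Z-\mu)-v$, so that $\E[H\mid W]=0$. Applying Lemma \ref{lem:gauss} conditionally on $B$ gives
\[
\E[HZ^2]=2\E v,\qquad \E[H\psi(B)]=0,\qquad \E H^2=\E v+\E v^2 .
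\]
Project $Z^2-\E[Z^2\mid W]$ onto the orthogonal complement of $H$. The result has squared norm
\[
Q'=Q-\frac{4(\E v)^2}{\E v+\E v^2}\ge0 .
\]
Its inner product with $\psi(B)-\bar\psi$ is $-\chi$. So $\chi^2\le Q'\,\E\Var(\psi(B)\mid W)$.

Put $x=\gamma_\star\sigma^2$. By \eqref{fixed}, $\E v^2\le\E v+x$, and hence
\[
D-Q'\ge2x-2\E v+\frac{4(\E v)^2}{2\E v+x}=2x-\frac{2x\,\E v}{2\E v+x}\ge x .
\]
Thus $D\ge x$ and $\Sigma(\psi,0)\ge(x/D)\,\E\Var(\psi(B)\mid W)$. The last expectation is positive for $\psi\ne0$, because the law of $B$ given $W$ is equivalent to $P$.

If $\cI(\psi,\omega)=0$, then $\bar\psi=0$, so $\chi=0$ and $\omega=0$. Gaussian convolution is injective on finite signed measures, so $\psi=0$ as well.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:average}]
Let $F$ be a function of $(\tau,\bbeta,y)$ that is smooth in $(\tau,y)$, and put
\[
\mathcal AF=\partial_\tau F-\tfrac12\Delta F+u\cdot\nabla F .
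\]
The Gaussian kernel solves the heat equation. Therefore $(\partial_\tau-\frac12\Delta)\cZ_\tau=0$ and $(\partial_\tau-\frac12\Delta)(\cZ_\tau\av F)=\cZ_\tau\av{\mathcal AF}$. It follows that
\[
(\partial_\tau-\tfrac12\Delta)\big(\cZ_\tau|\av F|^2\big)=\cZ_\tau\big\{-\|\nabla\av F\|^2+2\,\mathrm{Re}\big(\overline{\av F}\av{\mathcal AF}\big)\big\}.
\]
Integrating over $y$ and the design gives
\begin{equation}\label{heat}
\frac d{d\tau}\E|\av F|^2=-\E\|\nabla\av F\|^2+2\,\mathrm{Re}\,\E\big[\overline{\av F}\,\mathcal AF\big].
\end{equation}

For $F=u_i$ we have $\mathcal AF=0$. Summing \eqref{heat} over $i$ and using \eqref{tweedie} yields
\[
\int_{\sigma^2/2}^{2\sigma^2}\E\|\mathbf I_n/\tau-\Xi\|_F^2\,d\tau\le 2n/\sigma^2 .
\]
This gives the bound on $\Xi$. Next, $\mathcal AT_{r,\tau}=0$ and $\nabla T_{r,\tau}=\omega u/(\tau\sqrt p)$. So $|\mathcal AG|=t^2\omega^2\|u\|^2/(2\tau^2p)$, which has bounded mean. Since $|k|\le1$, \eqref{heat} with $F=G$ gives the bound on $\nabla k$.

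The pair $(\X_r,\beta_r)$ is independent of system $(r-1,\tau)$. Hence
\begin{equation}\label{reveal}
\E[G\mid\cD,\beta_r]=e^{\ii t\psi(\beta_r)/\sqrt p}\,k_{r-1,\tau}.
\end{equation}
The last assertion now follows from Pythagoras' theorem.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:conc}]
\textit{The mean.} Let $H_p(\tau)=-p^{-1}\E\log\cZ_\tau(\Y_{r,\tau})$. Multiplying the response by $\sqrt{p/r}$ turns the system into model \eqref{model} with $r$ columns and noise variance $\tau p/r$. The entropy is monotone in the noise variance, and the limit in Lemma \ref{lem:replica} is continuous in it. So that lemma gives
\[
H_p(\tau)\to\tfrac12\min_\gamma\Phi_{\alpha,\tau}(\gamma)+\tfrac\delta2\log(2\pi\delta)\quad\text{for every }\tau .
\]
By de Bruijn's identity, $H_p'=\E\|\bar u\|^2/(2p)$, and this is non-increasing by \eqref{heat}. Where the minimizer is unique, the limit is differentiable with derivative $\gamma(\alpha,\tau)/2$. Concavity gives $\E\|\bar u\|^2/p\to\gamma(\alpha,\tau)$.

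Write $\bar u_s$ for $\bar u$ in system $(r,s)$. For $s\ge\tau$ we have $\bar u_s=\E[\bar u_\tau\mid\cD_{r,s}]$, so $\E\|\bar u_\tau-\bar u_s\|^2=\E\|\bar u_\tau\|^2-\E\|\bar u_s\|^2$. Using concavity again,
\begin{equation}\label{slow}
\lim_{\epsilon\downarrow0}\ \limsup_p\ \sup_{\tau\le s\le\tau+\epsilon}p^{-1}\E\|\bar u_\tau-\bar u_s\|^2=0 .
\end{equation}

\textit{The variance of $\log\cZ_\tau(\Y_{r,\tau})$ is $O(p)$.} Apply the Efron--Stein inequality to the Gaussian block $(\X,N_\tau)$ and to the individual $\beta_j$. For the Gaussian block we use the Poincar\'e inequality. The gradient in $N_\tau$ is $-\bar u$, which contributes $O(p)$. The gradient in $\X$ is the posterior mean of $-\tilde u(\bbeta-\tilde\bbeta)^\top$, where $(\tilde\bbeta,\tilde u)$ is a posterior draw. Its expected squared Frobenius norm is $O(p^2)$ by the fourth moment assumption. The entries of $\X$ have variance $1/p$, so this also contributes $O(p)$.

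Resampling $\beta_j$ adds $a\X_j$ to the response, with $\E a^4<\infty$. By Jensen's inequality,
\[
\log\cZ_\tau(y+a\X_j)-\log\cZ_\tau(y)\ge-a\X_j\cdot\bar u-a^2\|\X_j\|^2/(2\tau).
\]
The left side has a symmetric law, and $\E(\X_j\cdot\bar u)^4\le\E(\X_j\cdot u)^4\le C$. So its second moment is $O(1)$.

\textit{Concentration.} By It\^o's formula and \eqref{tweedie},
\[
d\log\cZ_s(\Y_{r,s})=-\bar u_s\cdot dN_s+\big(\av{\|u\|^2}-n/s-\tfrac12\|\bar u_s\|^2\big)\,ds .
\]
The stochastic integral and the term $\av{\|u\|^2}-n/s$ are $O(\sqrt p)$ in $L^2$. Therefore $(\epsilon p)^{-1}\int_\tau^{\tau+\epsilon}\|\bar u_s\|^2ds$ has vanishing variance for each fixed $\epsilon$. By \eqref{slow}, it approximates $\|\bar u_\tau\|^2/p$ in $L^1$ as $\epsilon\downarrow0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:stein}]
Condition on the design and the coefficients. By \eqref{tweedie}, $w$ is a vector field in $N_\tau$ with Jacobian $\Xi$. Lemma \ref{lem:gauss} and (R1) give
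\begin{equation}\label{div}
\E(u\cdot w-\tr\Xi)^2=\E\|w\|^2/\tau+\E\|\Xi\|_F^2=O(p).
\end{equation}
Now $\bar u\cdot u=\|u\|^2-u\cdot w$ and $\|w\|^2=u\cdot w-\bar u\cdot w$. Also $\Var(\|u\|^2)=O(p)$, and $\tr\Xi$ is $\cD$-measurable. The two variance bounds follow. Since $\tr\Xi=\av{\|u\|^2}-\|\bar u\|^2$, (R2) and \eqref{div} also show that
\begin{equation}\label{Ulimit}
\tr\Xi/p\to U\quad\text{and}\quad u\cdot w/p\to U\qquad\text{in }L^1.
\end{equation}

Differentiating $k$ gives $\nabla k=-\av{Gw}+\ii t\omega\av{Gu}/(\tau\sqrt p)$. So (R1) implies
\begin{equation}\label{Gw}
\E\|\av{Gw}\|^2=O(1).
\end{equation}
By Lemma \ref{lem:gauss} and $\av w=0$,
\begin{align*}
\sqrt p\,(\Lambda_1-\Lambda_2)&=\E[q(G-k)(u\cdot w-\tr\Xi)]=\E\big[w\cdot\nabla\{q(G-k)\}\big]\\
&=\E[\nabla q\cdot\av{Gw}]+\frac{\ii t\omega}{\tau\sqrt p}\,\E[qG\,u\cdot w].
\end{align*}
The first term is $O(1)$, because $\|\nabla q\|\le3\|\nabla k\|$. By \eqref{Ulimit}, the second is $\sqrt p\,\{\ii t\omega U\Lambda_0/\tau+o(1)\}$.
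\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cavity}]
Use the subscript $c$ for the cavity system $(r-1,\tau)$, and write $x=\X_r$ and $B=\beta_r$. Let $\mathcal G$ be generated by $\X_1,\dots,\X_{r-1}$, $\Y_{r-1,\tau}$ and $B$. Then $x$ is independent of $\mathcal G$. The variable $Z=\sqrt p\,x\cdot\bar u_c/\|\bar u_c\|$ is standard normal and independent of $\mathcal G$; if $\bar u_c=0$, use any fixed unit vector in its definition. Put $W=B+Z/\sqrt\gamma$.

Let $\pi$ be the law of $\beta_r$ given $\cD$, and let $\pi_W$ be the law of $B$ given $W$. Put $\kappa(b)=\E[G\mid\cD,\beta_r=b]$. The proof has four steps.

\medskip
\noindent\textit{(i) Exact formulas.} For $b\in\R$ write $a=B-b$, so that $\Y_{r,\tau}-bx=\Y_{r-1,\tau}+ax$. Conditioning on $\beta_r=b$ therefore tilts the cavity posterior by $e^{-ax\cdot u_c}$ and replaces $u_c$ by $u_c+ax/\tau$. Put
\[
F(a)=\av{e^{-ax\cdot w_c}}_c,\qquad M(a)=\sqrt p\,\av{(G_c-k_c)e^{-ax\cdot w_c}}_c .
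\]
Then
\begin{align*}
\pi(db)&\propto\exp\{-a^2\|x\|^2/(2\tau)-ax\cdot\bar u_c\}\,F(a)\,P(db),\\
\kappa(b)&=\av{G_c\,e^{\ii t\Theta/\sqrt p}\,e^{-ax\cdot w_c}}_c\big/F(a),\\
\Theta&=\psi(b)+\frac\omega\tau\Big(ax\cdot\bar u_c+ax\cdot w_c+\frac{a^2\|x\|^2}{2\tau}\Big).
\end{align*}

\medskip
\noindent\textit{(ii) Approximations.} Let $\mathcal H_L$ be the event that the cavity posterior satisfies \eqref{hyp} in Lemma \ref{lem:proj}, with $\tilde G=G_c-k_c$. For large $L$, Jensen's inequality gives $\E\av{e^{\|w_c\|^2/L}}_c\le\E e^{4\|u\|^2/L}\le e^{Cp}$. Combining this with (R1), (R2), Lemma \ref{lem:stein} and \eqref{Gw}, Markov's inequality shows that $\liminf_p\Prob(\mathcal H_L)\to1$ as $L\to\infty$.

We have $\|x\|^2=\delta+o_\Prob(1)$ and $x\cdot\bar u_c=\sqrt\gamma Z+o_\Prob(1)$. By Lemma \ref{lem:proj}(a) and \eqref{Ulimit}, $F$ and its first two derivatives converge in probability to those of $e^{a^2U/2}$, uniformly on compact sets. Also $M$ and $M'$ are $O_\Prob(1)$ uniformly on compact sets.

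Since $\delta/\tau_0-U=\gamma$, the density of $\pi$ is proportional to $e^{-\gamma(W-b)^2/2}\{1+o_\Prob(1)\}$, uniformly on compact sets. Both $\pi$ and $\pi_W$ have expectation $P$, so they are tight. Hence, uniformly on compact sets,
\begin{equation}\label{ap1}
d\pi/d\pi_W=1+o_\Prob(1).
\end{equation}

Next,
\[
\E[x\cdot u\mid\cD,\beta_r=b]=x\cdot\bar u_c+a\|x\|^2/\tau-F'(a)/F(a)=\gamma(W-b)+o_\Prob(1).
\]
The variable $x\cdot u$ has bounded moments of every order, so we may integrate this against $\pi$. By \eqref{reveal} and (R3), we also have $k-k_c\to0$ in $L^2$. Thus
\begin{equation}\label{ap2}
\varrho=\varrho_\infty+o_\Prob(1),\qquad q=q_c+o_\Prob(1).
\end{equation}

Finally, expand $e^{\ii t\Theta/\sqrt p}$ to first order. The remainder contributes $O_\Prob(1/p)$ to $\kappa(b)$, because $F''$ is bounded in probability. We also have
\[
\av{G_c\,x\cdot w_c\,e^{-ax\cdot w_c}}_c=-k_cF'(a)-M'(a)/\sqrt p .
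\]
Using $\delta/\tau_0=U+\gamma$, we obtain, uniformly for $b$ in compact sets,
\begin{equation}\label{ap3}
\sqrt p\,\{\kappa(b)-\kappa(B)\}=e^{-a^2U/2}M(a)+\ii tk_c\,\Psi+o_\Prob(1),
\end{equation}
where
\[
\Psi=\psi(b)-\psi(B)+\frac\omega\tau\Big(a\sqrt\gamma Z+\frac{a^2(\gamma-U)}2\Big).
\]

\medskip
\noindent\textit{(iii) Taking expectations.} Given $\cD$, the variable $B$ has law $\pi$. So the quantity in the lemma equals
\begin{equation}\label{target}
\frac12\,\E\Big[q\varrho\int\{f(b)-f(B)\}\,\sqrt p\,\{\kappa(b)-\kappa(B)\}\,\pi(db)\Big].
\end{equation}
Consider the joint law in which $b$ is drawn from $\pi$. By (R3) and Lemma \ref{lem:average}, $\sqrt p\,\{\kappa(b)-\kappa(B)\}$ is bounded in $L^2$. Since $f(B)\in L^4$ and $\varrho$ has bounded moments, $\varrho\{f(b)-f(B)\}$ is bounded in $L^3$. So the integrand is bounded in $L^{6/5}$. Restricting it to $\mathcal H_L\cap\{|B|\le L,\ |b|\le L\}$ changes \eqref{target} by an amount whose limit superior tends to zero as $L\to\infty$.

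In the restricted expression, substitute \eqref{ap1}--\eqref{ap3}. The new expression inside the expectation is also uniformly integrable, by Lemma \ref{lem:proj}(a). So the expectation changes by $o(1)$.

After this substitution, every factor other than $M(a)$ is a function of $b$, $Z$ and $\mathcal G$. We may therefore replace $M(a)$ by $\E[M(a)\mid\mathcal G,Z]$. By Lemma \ref{lem:proj}(b), this replaces $e^{-a^2U/2}M(a)$, up to an error $o(1)$, by
\[
\frac{a^2}2\Gamma_1-\frac{aZ}{\sqrt\gamma}\Gamma_2,\qquad \Gamma_1=\frac{\av{\tilde G\|w_c\|^2}_c}{\sqrt p},\quad \Gamma_2=\frac{\av{\tilde G\,\bar u_c\cdot w_c}_c}{\sqrt p}.
\]
By Lemma \ref{lem:stein}, $\Gamma_1$ and $\Gamma_2$ are bounded in $L^2$. When $b$ is drawn from $\pi_W$, the variable $\tilde Z=\sqrt\gamma(W-b)$ is standard normal, so $a=(\tilde Z-Z)/\sqrt\gamma$ has all moments. We may thus let $L\to\infty$ and remove the restriction. The cavity quantities are independent of $(B,Z,b)$, so \eqref{target} equals
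\begin{equation}\label{almost}
\frac12\,\E\Big[\varrho_\infty\{f(b)-f(B)\}\Big\{\frac{a^2}2\E[q_c\Gamma_1]-\frac{aZ}{\sqrt\gamma}\E[q_c\Gamma_2]+\ii t\,\E[q_ck_c]\,\Psi\Big\}\Big]+o(1).
\end{equation}

\medskip
\noindent\textit{(iv) Identifying the coefficients.} The variable $R$ is the same in both systems, and $G-G_c$ and $k-k_c$ tend to zero in $L^2$. So $\Lambda_0$ and $\Lambda_1=\E[q(G-k)R]$ differ by $o(1)$ between the two systems. By Lemma \ref{lem:stein}, so does $\Lambda_2$. Since $\|w\|^2=\|u\|^2-2\bar u\cdot u+\|\bar u\|^2$, it follows that
\begin{align*}
\E[q_c\Gamma_2]&=\Lambda_2+o(1),\\
\E[q_c\Gamma_1]&=\Lambda_1-2\Lambda_2+o(1)=-\Lambda_2+\frac{\ii t\omega U}{\tau}\Lambda_0+o(1).
\end{align*}
The terms containing $U$ cancel in \eqref{almost}. The inner braces become
\[
\ii t\Lambda_0\{\psi(b)-\psi(B)\}+\Lambda\Big(\frac{a^2}2+\frac{aZ}{\sqrt\gamma}\Big)=\ii t\Lambda_0\{\psi(b)-\psi(B)\}+\frac\Lambda{2\gamma}(\tilde Z^2-Z^2).
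\]
Given $W$, the pairs $(B,Z)$ and $(b,\tilde Z)$ are independent and identically distributed. This gives the stated conditional covariances.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:scalar}]
Since $\E[\psi(B)Z^2]=0$, we have $\E\Cov(\psi(B),Z^2\mid W)=-\chi$.

Regard conditional expectations as functions of $y=\sqrt\gamma W$. For such a function $F$, Gaussian integration by parts gives $\E[\mu F']=\E[ZF']=\E[(Z^2-1)F]$. For $F=\bar\psi$ we have $F'=-\Cov(Z,\psi(B)\mid W)$, which gives the second identity. For $F=\E[Z^2\mid W]$ we have $F'=2\mu-\Cov(Z,Z^2\mid W)$ and $\E[(Z^2-1)F]=2-Q$. Since $\E\mu^2=1-\E v$, the third identity follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:test}]
Let $x_i$ denote the rows of $\X$, and put
\[
\widehat m_2=\frac p{n(n-1)}\sum_{i\ne i'}Y_iY_{i'}\,x_i\cdot x_{i'},\qquad \widehat m_1=\frac{\|\Y\|^2}n-\widehat m_2 .
\]
Condition on $\bbeta$, and put $e=\|\bbeta\|^2/p$. The conditional mean of $\widehat m$ is $(\sigma^2,e)$.

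The kernel $pY_1Y_2\,x_1\cdot x_2$ has second moment at most $Cp(\sigma^2+e)^2$. Its conditional mean given the first row is $Y_1\,x_1\cdot\bbeta$, whose second moment is at most $C(\sigma^2+e)^2$. By the variance formula for $U$-statistics, both coordinates of $\widehat m$ have conditional variance at most $C(\sigma^2+e)^2/p$. They are Gaussian polynomials of degree at most four. By hypercontractivity, their fourth central moments are at most $C(\sigma^2+e)^4/p^2$. The eighth moment assumption gives $\E_\phi e^4\le C\sigma^8$ and $\E_\phi(e-\E_\phi e)^4\le C\sigma^8/p^2$. This proves the first claim.

The ratio $\E_\phi\beta_1^2/\sigma^2$ is a non-constant affine function of $\rho$. So $m$ is injective, and its inverse is Lipschitz near $m(\phi_\star)$. This proves the second claim.
\end{proof}

\section{Preliminary Lemmas}

\begin{lemma}[{\citet[Theorem 1]{barbier2019}, for the linear Gaussian channel}]\label{lem:replica}
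Under Assumption \ref{asm1}, the conditional differential entropy of $\Y$ given $\X$, divided by $p$, converges to
\[
\frac12\min_{\gamma>0}\Big\{\sigma^2\gamma-\delta\log\frac\gamma{2\pi\delta}+2\iota(\gamma)\Big\}.
\]
\end{lemma}

\begin{lemma}[Gaussian Integration by Parts; see \citet{bellec2021}]\label{lem:gauss}
Let $N\sim\cN(0,\tau\mathbf I_n)$ and $u=N/\tau$. Let $F:\R^n\to\R^n$ and $f:\R^n\to\mathbb C$ be smooth, and suppose that they and their first derivatives have polynomial growth. Then
\[
\E[(u\cdot F-\mathrm{div}\,F)f]=\E[F\cdot\nabla f],\qquad \E(u\cdot F-\mathrm{div}\,F)^2=\E\|F\|^2/\tau+\E\tr\{(\nabla F)^2\}.
\]
\end{lemma}

\begin{lemma}[Gaussian Projections]\label{lem:proj}
Fix $L\ge1$ and $\bar u\in\R^n$. Under a probability measure $\av\cdot$, let $w\in\R^n$ and $\tilde G\in\mathbb C$ be centered, with $|\tilde G|\le2$. Put $\Xi=\av{ww^\top}$, $U_p=\tr\Xi/p$ and $\gamma_p=\|\bar u\|^2/p$. Suppose that
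\begin{equation}\label{hyp}
\begin{gathered}
L^{-1}\le\gamma_p\le L,\qquad \av{e^{\|w\|^2/L}}\le e^{Lp},\qquad \|\av{\tilde Gw}\|\le L,\\
\|\Xi\|_F^2+\av{(\|w\|^2-pU_p)^2}+\av{(\bar u\cdot w)^2}\le Lp .
\end{gathered}
\end{equation}
For $x\sim\cN(0,\mathbf I_n/p)$, put $F(a)=\av{e^{-ax\cdot w}}$ and $M(a)=\sqrt p\,\av{\tilde Ge^{-ax\cdot w}}$. The following hold uniformly under \eqref{hyp}, with suprema taken over real $|a|\le2L$.
\begin{enumerate}[label=(\alph*)]
\item For $j=0,1,2$,
\[
\E\sup_a|\partial_a^j\{F(a)-e^{a^2U_p/2}\}|^2\to0,\qquad \E\sup_a|\partial_a^jM(a)|^2=O(1).
\]
\item With $\Gamma_1=\av{\tilde G\|w\|^2}/\sqrt p$ and $\Gamma_2=\av{\tilde G\,\bar u\cdot w}/\sqrt p$,
\[
\E\sup_a\Big|\E[M(a)\mid x\cdot\bar u]-e^{a^2U_p/2}\Big(\frac{a^2}2\Gamma_1-\frac{a\,x\cdot\bar u}{\gamma_p}\Gamma_2\Big)\Big|^2\to0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $L_1=L(L+2)$. For every fixed $C$ and large $p$, the exponential moment in \eqref{hyp} gives
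\[
\av{1\{\|w\|^2>L_1p\}\,e^{C\|w\|^2/p}}\le e^{-p}.
\]
So, up to exponentially small errors, the Taylor remainders below may be bounded as if $\|w\|^2\le L_1p$. Note also that $U_p\le L^2$ by Jensen's inequality.

For part (a), let $a$ be complex with $|a|\le2L+1$. Put $e=\exp\{a^2\|w\|^2/(2p)\}$ and $e_0=e^{a^2U_p/2}$, so that $\av{|e-e_0|^2}=O(1/p)$. Let the subscripts $1$ and $2$ denote independent copies under $\av\cdot$. Then $\av{(w_1\cdot w_2)^2}=\|\Xi\|_F^2\le Lp$. Integrating over $x$ gives $\E F(a)=\av e$ and
\[
\E|F(a)-\av e|^2=\av{e_1\bar e_2\,(e^{|a|^2w_1\cdot w_2/p}-1)}=O(p^{-1/2}).
\]
In the same way,
\begin{align*}
\E|M(a)|^2&=p\,\av{\tilde G_1e_1\,\overline{\tilde G_2e_2}\;e^{|a|^2w_1\cdot w_2/p}}\\
&=p\,|\av{\tilde Ge}|^2+|a|^2\|\av{\tilde Gew}\|^2+O(1).
\end{align*}
Here $\av{\tilde Ge}=\av{\tilde G(e-e_0)}=O(p^{-1/2})$. Also $\av{\tilde Gew}=e_0\av{\tilde Gw}+\av{\tilde G(e-e_0)w}$ has norm $O(1)$, by the Cauchy--Schwarz inequality. Both $F$ and $M$ are entire in $a$, so Cauchy's formula gives part (a).

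For part (b), note that given $x\cdot\bar u$, the variable $x\cdot w$ is normal. Its mean is $(x\cdot\bar u)(\bar u\cdot w)/\|\bar u\|^2$, and its variance is $\{\|w\|^2-(\bar u\cdot w)^2/\|\bar u\|^2\}/p$. Therefore
\[
\E[e^{-ax\cdot w}\mid x\cdot\bar u]=e^{a^2U_p/2}\exp\Big\{-\frac{a\,x\cdot\bar u}{\gamma_p}\,\frac{\bar u\cdot w}p+\frac{a^2}2\Big(\frac{\|w\|^2}p-U_p\Big)-\frac{a^2}{2\gamma_p}\Big(\frac{\bar u\cdot w}p\Big)^2\Big\}.
\]
Expand the last exponential to first order in $\bar u\cdot w/p$ and $\|w\|^2/p-U_p$. The remainder is at most $Ce^{C|x\cdot\bar u|}$ times the sum of their squares, and this sum has average $O(1/p)$ by \eqref{hyp}. Multiply by $\sqrt p\,\tilde G$ and average. The constant term vanishes because $\av{\tilde G}=0$, the linear terms give the stated expression, and the remainder is $O(p^{-1/2})$ in $L^2$.
\end{proof}

\end{document}
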